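\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,bookmarks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\TC}{\operatorname{TC}}

\title{Undecidability in configuration spaces of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm computes the cohomological dimension of a graph braid group from the graph and the number of particles. The same holds for the homotopy dimension and the Lusternik--Schnirelmann category of ordered and unordered configuration spaces of graphs, and for the topological complexity of the ordered ones. The proof builds graphs on which top-dimensional cycles, with arbitrary local coefficients, are forced to solve a prescribed system of linear equations over a product of two free groups.

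As further applications we show that, for each number of particles, maximal dimension is detected by a finite list of subgraphs which cannot be computed from that number, and that nonvanishing of ordinary homology in the top degree is a PSPACE-complete problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite graph. Write
\[
Conf_n(\Gamma):=\{(x_1,\ldots,x_n)\in\Gamma^n \mid x_i\neq x_j \text{ for } i\neq j\}
\]
and $UConf_n(\Gamma):=Conf_n(\Gamma)/S_n$. When $\Gamma$ is connected and has a vertex of valence at least three, these spaces are connected and aspherical \cite{Abr}. Their fundamental groups are the pure graph braid group $P_n\Gamma$ and the graph braid group $B_n\Gamma$.

A basic goal of the subject is to read the topology of these spaces off the graph. Agarwal--Banks--Gadish--Miyata \cite{ABGM} lifted deletion and contraction to the level of spaces, so that induction on the graph could reach fundamental groups and other invariants beyond ordinary homology. This paper shows that there is a limit to every such method: already the homotopy dimension of the configuration space is not a computable function of $(\Gamma,n)$.

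The proof consists of two constructions.
\begin{itemize}
\item Consider $k$ particles, each confined to a small graph of its own, with some pairs of edges forbidden from being occupied together. We build a single graph $\Gamma$ and a number $n$ for which the $n$-cycles of $UConf_n(\Gamma)$ reproduce the $k$-cycles of this constrained system (\S\ref{sec:realization}). The main difficulty is to exclude all other cycles, for all local coefficients, although the particles are free to go anywhere on $\Gamma$.
\item We encode the word problem of any finitely presented group in the twisted top homology of a constrained system of five particles (\S\ref{sec:encoding}).
\end{itemize}

We now state the consequences.

\subsection{Application 1: the dimension of graph braid groups}
Suppose $\Gamma$ is connected and has $m\geq1$ vertices of valence at least three. \'Swi\k{a}tkowski \cite{Swi} proved that
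\[
\min(\lfloor n/2\rfloor,m)\leq \cd B_n\Gamma\leq\min(n,m).
\]
This determines the dimension in the stable range $n\geq 2m$, and for trees the lower bound is always the answer \cite{FS}. Our main result is that there is no way to determine it in general.

\begin{theorem}\label{thm:main}
There is an algorithm that takes a finite presentation of a group $Q$ and a word $w$ in its generators, and returns a connected graph $\Gamma$ and an integer $n$ with the following properties.
\begin{enumerate}
\item If $w\neq1$ in $Q$, then $B_n\Gamma$ and $P_n\Gamma$ have cohomological dimension $n$, both over $\Z$ and over $\Q$.
\item If $w=1$ in $Q$, then $UConf_n(\Gamma)$ and $Conf_n(\Gamma)$ are homotopy equivalent to complexes of dimension at most $n-1$.
\end{enumerate}
Consequently the cohomological dimension of these groups, and the homotopy dimension and Lusternik--Schnirelmann category of these spaces, are not computable from $(\Gamma,n)$.
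\end{theorem}

\begin{remark}
Graph braid groups themselves have solvable word problem, and they embed in right-angled Artin groups \cite{CW}. The group $Q$ enters only through the coefficients of homology, by a linear version of Mihailova's construction \cite{Mih}.
\end{remark}

\subsection{Application 2: motion planning}
Farber's topological complexity \cite{Far} of $Conf_n(\Gamma)$ measures the number of continuous rules needed to steer $n$ robots on $\Gamma$ without collisions. We normalize it by $\TC(\mathrm{point})=0$. Knudsen \cite{Knu22} proved Farber's conjecture that it equals $2m$ when $m\geq2$ and $n\geq2m$. It is known for all $n$ on trees and banana graphs \cite{LRM}; see \cite[\S1.2]{Knu23} for questions about unstable values. These results have no effective extension to all graphs and all $n$.

\begin{theorem}\label{thm:TC}
In Theorem \ref{thm:main} one can arrange that $\TC(Conf_n(\Gamma))=2n$ if $w\neq1$, and $\TC(Conf_n(\Gamma))\leq 2n-2$ if $w=1$. Thus no algorithm computes the topological complexity of ordered configuration spaces of graphs.
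\end{theorem}

\subsection{Application 3: finite lists of graphs}
A theme of \cite{ABGM} and \cite{KR} is that, for fixed $n$, finitely many graphs should account for the homology of all configuration spaces. The Noetherian property of the graph minor category invoked in \cite{ABGM} has since been disproved by Ai--Shi \cite{AS}, and we do not use it. For the existence of twisted top homology, a finiteness statement does hold, but it cannot be made effective.

\begin{corollary}\label{cor:lists}
For every $n\geq 1$ there is a finite set of graphs $\mathcal O_n$ such that $H_n(UConf_n(\Gamma);M)\neq0$ for some local system $M$ if and only if $\Gamma$ has a subgraph homeomorphic to a member of $\mathcal O_n$. No algorithm produces such a set from $n$.
\end{corollary}

In particular, it is necessary in Theorem \ref{thm:main} that $n$ be allowed to vary.

\subsection{Application 4: ordinary homology}
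With constant coefficients the homology is computable. An \cite{An} recently showed that in the unordered case it contains torsion of every order. We determine how hard it is to decide whether the top group vanishes.

\begin{theorem}\label{thm:pspace}
Fix a prime field $\F$. Given $\Gamma$ and $n$, deciding whether $H_n(Conf_n(\Gamma);\F)\neq0$ is PSPACE-complete. So is deciding whether $H_n(UConf_n(\Gamma);\F_2)\neq0$.
\end{theorem}

Hence, unless $\mathrm{NP}=\mathrm{PSPACE}$, nonvanishing cannot be characterized by the presence of any efficiently recognizable kind of subgraph or minor. The analogous problem for clique complexes was shown to be $\mathrm{QMA}_1$-hard by Crichigno--Kohler \cite{CK} and PSPACE-complete by Rudolph \cite{Rud}.

The graphs in Theorem \ref{thm:main} are not planar, and Theorem \ref{thm:TC} uses the labels on the particles. We leave the following open.

\begin{problem}
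Is $\cd B_n\Gamma$ computable for planar $\Gamma$? Is $\TC(UConf_n(\Gamma))$ computable?
\end{problem}

\section{Key Lemma}\label{sec:key}

Let $D_n(\Gamma)\subseteq\Gamma^n$ be the union of the products of $n$ pairwise disjoint closed cells, and let $UD_n(\Gamma)=D_n(\Gamma)/S_n$. If $\Gamma$ is subdivided finely enough, the inclusions of these cube complexes in $Conf_n(\Gamma)$ and $UConf_n(\Gamma)$ are homotopy equivalences \cite{Abr,PS}. So $B_n\Gamma$ has a finite classifying space of dimension at most $n$. For such a group the homological and cohomological dimensions agree, and they do not change on passing to a subgroup of finite index \cite{Bie}. Therefore $\cd B_n\Gamma=\cd P_n\Gamma$, and this number is $n$ exactly when $H_n(UConf_n(\Gamma);M)\neq0$ for some local system $M$.

Now let $\Gamma$ be any simple graph. The $n$-cubes of $UD_n(\Gamma)$ correspond to \emph{matchings}, meaning sets of $n$ pairwise disjoint closed edges. The \emph{support} of a cellular $n$-chain, with any local coefficients, is the set of matchings with nonzero coefficient. An edge \emph{covers} its two endpoints. For constant coefficients, a description of top homology by matchings appears in \cite[\S3.1]{An}.

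\begin{lemma}\label{lem:key}
Let $\Gamma$ be simple and let $M$ be a local system on $UConf_n(\Gamma)$.
\begin{enumerate}
\item Let $\mu$ be in the support of an $n$-cycle of $UD_n(\Gamma)$, and let $v$ be an endpoint of $f\in\mu$. There is an edge $f'\neq f$ at $v$ such that replacing $f$ by $f'$ gives another matching in the support.
\item $H_n(UConf_n(\Gamma);M)$ is the group of cellular $n$-cycles of $UD_n(\Gamma)$.
\end{enumerate}
The same holds for ordered configurations.
\end{lemma}

We call the replacement in (1) a \emph{pivot} of $f$ at $v$. We may choose $f$ and $v$, but have no control over $f'$.

\begin{proof}
The face of $\mu$ obtained by replacing $f$ with $v$ receives a nonzero contribution from $\mu$ under the boundary map. It must therefore be a face of a second cube in the support, which proves (1).

For (2), let $\Gamma'$ be a fine subdivision. A subdivision of $UD_n(\Gamma)$ is a subcomplex of $UD_n(\Gamma')$, and there are no cells above dimension $n$. Let $\mu$ be in the support of an $n$-cycle of $UD_n(\Gamma')$. Pivots at bivalent vertices slide any member of $\mu$ to any position along the edge of $\Gamma$ containing it, with the other members fixed. If two members lay in equal or adjacent edges of $\Gamma$, we could slide both until they covered the same vertex. This is impossible in a matching, so the cycle lies in the subcomplex. The ordered case is identical.
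\end{proof}

\section{Realization}\label{sec:realization}

A \emph{system} consists of oriented graphs $G_1,\ldots,G_k$ and a set of \emph{forbidden pairs} $\{e,f\}$, where $e$ and $f$ are edges of different graphs. Each $G_j$ is required to have no loops, at least one edge, and at most three vertices; multiple edges are allowed. Thus \emph{any two edges of $G_j$ share a vertex}. The complex of the system is the subcomplex
\[
K\subseteq G_1\times\cdots\times G_k
\]
formed by the cells whose factors include no forbidden pair. Such complexes are examples of the coordination spaces of \cite{GL}.

A \emph{relay} of width $r\geq2$ is the graph with six layers of vertices
\[
\{x\},\quad A,\quad B=\{b_1,\ldots,b_r\},\quad C=\{c_1,\ldots,c_r\},\quad D,\quad\{y\},
\]
where $|A|=|D|=r$, and with an edge between any two vertices in consecutive layers. We call $x,y$ the \emph{terminals} and the other vertices \emph{inner}.

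Given a system, choose for each edge $e$ an integer $r_e\geq2$ greater than the number of forbidden pairs containing $e$. Construct a simple graph $\Gamma$ as follows.
\begin{itemize}
\item Replace each edge $e$ by a relay of width $r_e$, with $x$ at the tail of $e$ and $y$ at its head. This turns $G_j$ into a graph $\widehat G_j$, called a \emph{block}. Let $\widehat G$ be the disjoint union of the blocks.
\item For each forbidden pair $\{e,f\}$, reserve an edge $b_ic_i$ with $i<r_e$ in the relay of $e$, and likewise one in the relay of $f$. No edge is reserved twice. Identify the midpoints of the two reserved edges to a new vertex, called a \emph{crossing}.
\end{itemize}
Every edge of $\Gamma$ belongs to exactly one relay. Finally set
\[
n_j=1+\sum_{e\in E(G_j)}(2r_e-2),\qquad n=n_1+\cdots+n_k .
\]

Suppose that an abelian group $M$ is equipped with an automorphism $g_e$ for each edge $e$ of the system, and that $g_e$ and $g_f$ commute whenever $e$ and $f$ have different heads. This defines a local system on $K$, with transport $g_e$ along $e$. It also defines one on $Conf_n(\Gamma)$: apply $g_e$ when a particle arrives at the head of $e$ from within the relay of $e$, and $g_e^{-1}$ for the reverse move. This rule is consistent on squares of the cubical model, since two particles moving along disjoint edges arrive at different vertices. We call these local systems \emph{elementary} and denote both by $M$.

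\begin{theorem}\label{thm:realization}
Let $K$, $\Gamma$ and $n$ be as above.
\begin{enumerate}
\item If $H_n(UConf_n(\Gamma);M)\neq0$ for a local system $M$, then there is a map $\iota:K\to UConf_n(\Gamma)$, which lifts to $Conf_n(\Gamma)$, such that $H_k(K;\iota^*M)\neq0$.
\item If $H_k(K;M)\neq0$ for an elementary $M$, then $H_n(Conf_n(\Gamma);M)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
By Lemma \ref{lem:key} there is a nonzero $n$-cycle $z$ on $UD_n(\Gamma)$. Let $\mu$ be a matching in its support. A pivot at an inner vertex keeps an edge in its relay.

Call a set $S\subseteq\mu$ of edges in one relay \emph{tidy} if it covers only inner vertices. An inner vertex meets at most one edge leading to a terminal or a crossing. So we can make $S$ tidy by pivoting each offending edge once, at its inner endpoint. The \emph{type} of a tidy set is the triple $(p,q,s)$ counting its edges between $A$ and $B$, between $B$ and $C$, and between $C$ and $D$. In a relay of width $r$ we have $p+q\leq r$ and $q+s\leq r$. Hence a tidy set of $2r-1$ edges has one of the types
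\begin{equation}\label{eq:types}
(r,0,r-1),\qquad(r-1,1,r-1),\qquad(r-1,0,r).
\end{equation}

\emph{Step 1. If $|S|=2r-1$, then by pivoting only edges of $S$, at inner vertices, we can make $S$ cover either prescribed terminal.}

By symmetry consider $y$. Make $S$ tidy. If it has the first type in \eqref{eq:types}, pivot at $b_r$. All of $A$ is covered and $b_r$ is not adjacent to a crossing, so the result has the second type. We may thus assume that $S$ covers $C$. Now pivot an edge between $C$ and $D$ at its endpoint in $D$. The new edge must lead to $y$.

\emph{Step 2. In every block, one relay contains $2r_e-1$ edges of $\mu$ and each of the others contains $2r_e-2$.}

If a relay contained $2r_e$ or more edges, we could use Step 1 to move one of them onto $y$, and then use Step 1 on $2r_e-1$ other edges to move a second one onto $y$. If two relays of one block each contained $2r_e-1$ edges, we could move an edge of each onto a common terminal. Neither outcome is a matching. So the $j$th block contains at most $n_j$ edges. As $n=\sum n_j$, all these bounds are attained.

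Call the relays with $2r_e-1$ edges \emph{active}. Step 2 applies to every matching in the support, so no pivot moves an edge to a different block. In particular, a pivot at a crossing exchanges the two halves of a reserved edge. Thus when $\mu$ contains half of a reserved edge, the rest of $\mu$ avoids both endpoints of that edge.

Replacing such halves by whole edges turns the support into a family of matchings of $\widehat G$. This family still admits all pivots, and none of its members contains two edges through the same crossing. In the next two steps we work with this family, so tidy just means avoiding the terminals.

\emph{Step 3. The two relays of a forbidden pair are never both active.}

It is enough to show that pivots within an active relay can produce any given edge $b_ic_i$, since we could then occupy the crossing twice. Make the relay tidy. In the third type of \eqref{eq:types}, a pivot at a vertex of $C$ gives the second type, as $D$ is covered. In the second type, pivoting the middle edge at its endpoint in $B$ gives the first, as $C$ is covered.

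So assume the type is $(r,0,r-1)$. Pivot at $b_i$, obtaining an edge $b_ic$, and then pivot at $c$. Since $B$ is covered, the type becomes $(r-1,0,r)$, and $b_i$ is now the only uncovered vertex of $B$. A pivot at $c_i$ must produce $b_ic_i$.

\emph{Step 4. Pivots within an inactive relay can bring it to type $(r-1,0,r-1)$.}

Make the relay tidy. Up to reflection, the other possible types are
\[
(r,0,r-2),\qquad(r-2,2,r-2),\qquad(r-1,1,r-2).
\]
In the first, $A$ is covered, so a pivot at a vertex of $B$ gives the third. In the second, $C$ is covered, so pivoting a middle edge at its endpoint in $B$ also gives the third. In the third, $B$ is covered, so pivoting the middle edge at its endpoint in $C$ finishes the step.

\emph{Step 5. Construction of $\iota$.}

By \eqref{eq:types} and Step 4, some matching in the support contains a set $\rho$ of $n-k$ edges that has type $(r_e-1,0,r_e-1)$ in every relay. In each relay $\rho$ leaves one vertex of each layer uncovered, and these vertices span a path from $x$ to $y$. The paths embed each $G_j$ in $\Gamma$, away from $\rho$. Paths in different blocks can meet only if their edges form a forbidden pair. We therefore get a map $K\to Conf_n(\Gamma)$ by placing $k$ particles according to these embeddings and the remaining ones at the midpoints of $\rho$. Let $\iota$ be its projection to $UConf_n(\Gamma)$.

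Consider any matching in the support that contains $\rho$. By Step 2 and the discussion after it, its other edges consist of one edge on the embedded copy of each $G_j$. By Step 3 their product is a cell of the subdivided complex $K$. So the coefficients of $z$ on these matchings form a nonzero $k$-chain on $K$ with coefficients in $\iota^*M$.

Distinct cells of dimension $k-1$ have distinct images, since every edge of $\Gamma$ determines its block. If $\sigma$ is such a cell, all $n$-cubes with face $\sigma\times\rho$ contain $\rho$. Hence the boundary of our chain at $\sigma$ equals, up to sign, the coefficient of $\partial z$ at $\sigma\times\rho$, which is zero. A nonzero cycle of top dimension is a nonzero homology class.
\end{proof}

For the converse we need a chain that carries one extra particle through a relay. Give each edge $f$ of a relay a variable $t_f$, and put $\partial_v=\sum_{f\ni v}\partial/\partial t_f$ for each vertex $v$. The following polynomials are modelled on the top cycles of complete bipartite graphs, the first of which is the fundamental class of the surface $D_2(K_{3,3})$; see \cite{Abr,An}.

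\begin{lemma}\label{lem:det}
There are homogeneous integer polynomials $T$ and $R$, of degrees $2r-1$ and $2r-2$, whose monomials are products of disjoint edges, such that
\[
\partial_xT=\partial_yT=R,\qquad \partial_vT=\partial_vR=0\quad\text{for all inner } v.
\]
Each has a coefficient equal to $\pm1$, and $R$ involves only edges between $A$ and $B$ or between $C$ and $D$.
\end{lemma}

\begin{proof}
Form the matrix with rows $\{x\}\cup B\cup D$ and columns $A\cup C\cup\{y\}$, with entry $t_f$ at each edge $f$ and $0$ elsewhere. Append two rows, the indicator vectors of $A\cup C$ and $C\cup\{y\}$. Append two columns, the indicator vectors of $\{x\}\cup B$ and $B\cup D$. Fill the $2\times2$ corner with zeros, and let $T$ be the determinant. Every term uses four appended entries, so $T$ has degree $(2r+3)-4$, and its monomials are products of disjoint edges.

Applying $\partial_v$ replaces the row or column of $v$ by the indicator vector of its neighbours, with zeros in the appended positions. For inner $v$ this repeats an appended row or column, so $\partial_vT=0$. The sum of the $\partial_v$ over the rows equals their sum over the columns, so $\partial_xT=\partial_yT$. Call this polynomial $R$. The operators commute, so $\partial_vR=0$ for inner $v$.

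The matrix for $\partial_xT$ has constant rows $1_A$, $1_{A\cup C}$, $1_{C\cup\{y\}}$, which reduce to $1_A,1_C,1_{\{y\}}$. Expand along the last of these, and reduce the appended columns to $1_B,1_D$. The resulting matrix is block triangular, and
\[
R=\pm\det\begin{pmatrix}(t_{ba})_{b\in B,a\in A}&\mathbf 1\\ \mathbf 1^{\top}&0\end{pmatrix}
\det\begin{pmatrix}(t_{dc})_{d\in D,c\in C}&\mathbf 1\\ \mathbf 1^{\top}&0\end{pmatrix}.
\]
Thus every set of disjoint edges of type $(r-1,0,r-1)$ has coefficient $\pm1$ in $R$. Adding to it the only available edge at $x$ gives a monomial with the same coefficient in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}(2)]
Let $z$ be a nonzero $k$-cycle on $K$, with coefficient $z(e_1,\ldots,e_k)\in M$ measured at the initial corner of the cell $e_1\times\cdots\times e_k$. Write $T_e,R_e$ for the polynomials of the relay of $e$, and put
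\[
Z=\sum_{e_1,\ldots,e_k} z(e_1,\ldots,e_k)\prod_{j}T_{e_j}\prod_{e\notin\{e_1,\ldots,e_k\}}R_e .
\]
This polynomial has degree $n$. It is nonzero, because the summands have different multidegrees in the relays and each product has a coefficient $\pm1$.

Each monomial of $Z$ is a matching of $\widehat G$, since the $R_e$ avoid the terminals. They also avoid the reserved edges, and $z$ vanishes on tuples containing a forbidden pair. So the edges of each monomial remain disjoint in $\Gamma$.

Orient the edges of each relay from $\{x\}\cup B\cup D$ to $A\cup C\cup\{y\}$. Give the ordered cube $f_1\times\cdots\times f_n$ the coefficient of $t_{f_1}\cdots t_{f_n}$ in $Z$. This is a nonzero $n$-chain on $D_n(\Gamma)$, whose boundary we may compute in $\widehat G^{\,n}$. On faces with a particle at an inner vertex $v$, the boundary coefficients are those of $\pm\partial_vZ=0$. On faces with a particle at a terminal $v\in G_j$, Lemma \ref{lem:det} shows that they are integer combinations of the expressions
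\[
\sum_{\operatorname{head}(e_j)=v}g_{e_j}z(e_1,\ldots,e_k)-\sum_{\operatorname{tail}(e_j)=v}z(e_1,\ldots,e_k),
\]
where the $e_i$ with $i\neq j$ are fixed. These vanish because $z$ is a cycle. Lemma \ref{lem:key} completes the proof.
\end{proof}

\begin{remark}\label{rem:labels}
Let $\varphi:\{1,\ldots,n\}\to\{1,\ldots,k\}$ have fibres of sizes $n_1,\ldots,n_k$. Keep only those cubes of the above chain in which each particle $i$ lies in block $\varphi(i)$. The result is a nonzero cycle $Z_\varphi$, as the cancellations took place in $\widehat G^{\,n}$, where the blocks are disjoint.
\end{remark}

\begin{corollary}\label{cor:constant}
For a field $\F$, we have $H_n(Conf_n(\Gamma);\F)\neq0$ if and only if $H_k(K;\F)\neq0$. For $\F=\F_2$ the same holds with $UConf_n(\Gamma)$.
\end{corollary}

\begin{proof}
We have $H_n(Conf_n(\Gamma);\F)=H_n(UConf_n(\Gamma);\F[S_n])$, and $\iota^*\F[S_n]$ is constant because $\iota$ lifts. Now apply Theorem \ref{thm:realization}. Over $\F_2$ orientations play no role, so the coefficients of $Z$ directly define a nonzero cycle on $UD_n(\Gamma)$.
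\end{proof}

\section{Encoding}\label{sec:encoding}

We first show that forbidden pairs can impose arbitrary linear conditions. A \emph{theta graph} has two vertices, with all edges directed from the first to the second.

\begin{lemma}\label{lem:register}
Let $\Lambda$ be a finite nonempty set of linear forms on $N=\Z^d$, where $d\geq 1$. One can construct a system of three theta graphs, with complex $K_0$ and an edge $v_\lambda$ for each $\lambda\in\Lambda$, such that the following hold naturally in an abelian group $M$.
\begin{enumerate}
\item The group of $3$-cycles of $K_0$ with coefficients in $M$ is $N\otimes M$.
\item Some $3$-cell has $v_\lambda$ as a factor, and the cycle $h\in N\otimes M$ has coefficient $\pm\lambda(h)$ on every such cell.
\item Let $o\in K_0$ be the triple of first vertices. A $3$-chain is a cycle as soon as its boundary vanishes on the $2$-cells containing $o$.
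\end{enumerate}
Any two of the three graphs are joined by a forbidden pair. The construction takes polynomial time if the forms are written in unary.
\end{lemma}

We call this system a \emph{register} for $(N,\Lambda)$.

\begin{proof}
Take a wedge of circles $\ell_\lambda$ and attach a disc $s_\lambda$ along each one. For each standard basis vector $\epsilon$ of $N$, attach a further disc along $\prod_\lambda\ell_\lambda^{-\lambda(\epsilon)}$. A $2$-cycle of this complex is given by arbitrary coefficients $h\in N\otimes M$ on the latter discs, and it has coefficient $\lambda(h)$ on $s_\lambda$.

Triangulate the complex and let $L$ be the barycentric subdivision. Colour each vertex of $L$ by the dimension of the simplex whose barycentre it is. Three vertices of different colours span a triangle exactly when they are pairwise adjacent. Choose a vertex $v_\lambda$ in the interior of $s_\lambda$.

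Take one theta graph for each colour, with one edge for each vertex of that colour, and forbid the nonadjacent pairs of different colours. The $3$-cells of $K_0$ are then the triangles of $L$, oriented by the order of the colours. The cycle condition on the $2$-cells containing $o$ is the simplicial cycle condition in $L$, and the opposite faces give the same equations. All the assertions follow.
\end{proof}

Next we turn to local coefficients. Let $\mathcal E$ be a finite set of integer matrices $c=(c_{ab})_{0\leq a,b\leq l}$. A \emph{solution} of $\mathcal E$ consists of an abelian group $M$, automorphisms $g_1,\ldots,g_l,g'_1,\ldots,g'_l$ with every $g_a$ commuting with every $g'_b$, and a nonzero $m\in M$ such that
\[
\sum_{a,b}c_{ab}\,g_ag'_b\,m=0\qquad\text{for all }c\in\mathcal E,
\]
where $g_0=g'_0=1$. The solution is \emph{complex} if $M$ is a complex vector space and the automorphisms are linear.

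\begin{proposition}\label{prop:five}
From $\mathcal E$ one can construct a system of five graphs whose complex $K$ has the following properties.
\begin{enumerate}
\item If $H_5(K;M)\neq0$ for some local system $M$, then $\mathcal E$ has a solution.
\item If $\mathcal E$ has a complex solution, then $H_5(K;M)\neq0$ for an elementary local system of complex vector spaces.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G$ have vertices $1,2,3$, taken modulo $3$, two edges $\alpha_i,\beta_i$ from $i$ to $i+1$ for each $i$, and further edges $\tau_1,\ldots,\tau_l$ from $1$ to $2$. Let $V=\Z^{l+1}$, with coordinates $u_0,\ldots,u_l$. To each edge $e$ assign a group $V_e$ and maps $\pi_e^-,\pi_e^+:V\to V_e$ as follows:
\[
\begin{array}{c|ccc}
e&V_e&\pi_e^-(u)&\pi_e^+(u)\\ \hline
\alpha_i&V&u&u\\
\beta_i&V&2u&u\\
\tau_j&\Z&u_0&u_j
\end{array}
\]
Let $H$ be the cokernel of
\[
\delta:V^3\to\bigoplus_eV_e,\qquad \delta(u^1,u^2,u^3)_e=\pi_e^+u^{\operatorname{head}(e)}-\pi_e^-u^{\operatorname{tail}(e)} .
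\]
Since $(\delta u)_{\alpha_i}-(\delta u)_{\beta_i}=u^i$, the map $\delta$ is split injective and $H$ is free. Moreover, after tensoring with any abelian group,
\begin{equation}\label{eq:rigid}
(\delta u)_{\alpha_i}=(\delta u)_{\beta_i}=0\quad\Longrightarrow\quad u^i=u^{i+1}=0 .
\end{equation}
It follows that no nonzero $\delta u$ is concentrated on one edge. So $V_e\to H$ is injective after tensoring with any abelian group, and we regard $V_e$ as a direct summand of $H$. The sum of the three $\alpha$-components vanishes on the image of $\delta$ and defines a map $\theta:H\to V$.

\emph{Claim. Let $M'$ be a local system on $G$, and let $(z_e)$ be a $1$-cycle with coefficients in $H\otimes M'$ such that $z_e\in V_e\otimes M'$ for all $e$. Let $u$ be $z_{\alpha_1}$ transported to the vertex $1$. Then $u=0$ only if $z=0$, and $u_j=g_ju_0$, where $g_j$ is transport along $\tau_j$ and back along $\alpha_1$.}

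Indeed, at a vertex $v$ the signed sum of the incident $z_e$ lies in the image of $\delta$. It has no component on the edges opposite $v$. By \eqref{eq:rigid} it is therefore the image of an element $u^v$ concentrated at $v$. This says that $z_e$, transported to $v$, is $\pi_e^+u^v$ or $\pi_e^-u^v$ according as $v$ is the head or the tail of $e$. The edges $\alpha_i$ show that $u^1=u$, and that $u^2,u^3$ are its successive transports, which gives the first assertion. The edge $\tau_j$ shows that $u^1_0$ is transported to $u^2_j$, which gives the second.

We now define the system. It consists of two copies $G,G'$ of the above graph and a register for $N=H\otimes H$. To each edge $e$ of $G$ associate a basis of the linear forms vanishing on $V_e\otimes H$, together with the forms $c\circ(\theta\otimes\theta)$ for $c\in\mathcal E$. Here $c$ is regarded as a form on $V\otimes V$. To each edge $f$ of $G'$ associate a basis of the forms vanishing on $H\otimes V_f$. Let $\Lambda$ consist of all these forms, and forbid each edge together with $v_\lambda$ for each of its forms $\lambda$. There are no forbidden pairs between $G$ and $G'$, so $K$ contains $G\times G'\times\{o\}$.

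(1) Let $z$ be a nonzero $5$-cycle. Transport its coefficient on each cell $e\times f\times\sigma$, within that cell, to $e\times f\times\{o\}$. By Lemma \ref{lem:register}(1) and (3), for fixed $e,f$ these coefficients form an element $z(e,f)\in H\otimes H\otimes M$. The cycle condition in the first two directions says that the $z(e,f)$ form a $2$-cycle on $G\times G'$ with coefficients in $H\otimes H\otimes M$. By Lemma \ref{lem:register}(2), the forbidden pairs say exactly that
\begin{equation}\label{eq:constraints}
z(e,f)\in V_e\otimes V_f\otimes M,\qquad c\big((\theta\otimes\theta)z(e,f)\big)=0\quad(c\in\mathcal E).
\end{equation}

Let $(m_{ab})$ be $z(\alpha_1,\alpha_1)$ transported to the vertex $(1,1)$. Let $g_j$ and $g'_j$ be the transports of the Claim in the two factors. The $g_j$ commute with the $g'_{j'}$, since they come from different factors of $\pi_1(G\times G')$. Applying the Claim in each variable shows that $(m_{ab})\neq0$ and that $m_{ab}=g_ag'_bm_{00}$. So $m_{00}\neq0$, and it is a solution by \eqref{eq:constraints}.

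(2) Given a complex solution, let transport in $G$ be $1$ along $\alpha_i$, the scalar $\frac12$ along $\beta_i$, and $g_j$ along $\tau_j$. Do the same in $G'$ using $g'_j$, and use trivial transport in the register. This local system is elementary, because the edges $\tau_j$ of one graph share their head. Put
\[
\mathbf m=(g_ag'_bm)_{a,b}\in V\otimes V\otimes M,\qquad z(e,f)=(\pi_e^-\otimes\pi_f^-)\mathbf m ,
\]
where $z(e,f)$ is measured at the initial corner. Transport along $e$ takes $z(e,f)$ to $(\pi_e^+\otimes\pi_f^-)\mathbf m$. So the boundary at $v\times f$ is the image under $\delta$ of $(1\otimes\pi_f^-)\mathbf m$ placed at $v$, and it vanishes in $H\otimes H\otimes M$. The same applies in the second variable. Finally $(\theta\otimes\theta)z(e,f)$ is either $\mathbf m$ or $0$, so \eqref{eq:constraints} holds. By Lemma \ref{lem:register}, the $z(e,f)$ define a nonzero $5$-cycle on $K$.
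\end{proof}

It remains to put the word problem in this form. As in Mihailova's construction, the two free groups act on the left and on the right of a common quotient.

\begin{lemma}\label{lem:word}
From a finite presentation of $Q$ and a word $w$ one can construct $\mathcal E$ so that it has no solution if $w=1$ in $Q$, and has a complex solution if $w\neq1$.
\end{lemma}

\begin{proof}
By adding generators for the identity, for inverses and for subwords, present $Q$ with generators $s_1,\ldots,s_{l-4}$ and relations of the form $s_as_b=s_d$, so that $s_1$ represents $w$. Add four generators $s_{l-3},\ldots,s_l$, also called $t,p,q,u$, and the two relations $ts_1=p$ and $s_1t=q$. Let $\mathcal E$ consist of the equations
\begin{align*}
g_ag'_a\,m&=m&&\text{for }1\leq a\leq l,\\
g_dg'_b\,m&=g_a\,m&&\text{for each relation }s_as_b=s_d,\\
g_u\,m&=g_p\,m-g_q\,m.
\end{align*}

Suppose $m$ is a solution. Let the free group $F$ on the $s_a$ act through the $g_a$, and let $I\subsetneq\Z[F]$ be the annihilator of $m$. The first equations give $g_a^{\pm1}m=(g'_a)^{\mp1}m$. Since $g'_a$ commutes with $\Z[F]$, the left ideal $I$ is two-sided. In the nonzero ring $\Z[F]/I$ all the relations $s_as_b=s_d$ hold, and $ts_1-s_1t=u$ is a unit. Hence $s_1\neq1$ in this ring, and so $w\neq1$ in $Q$.

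Conversely, suppose $s_1\neq1$ in $Q$. Choose a nontrivial character $\chi:\langle s_1\rangle\to\CC^\times$ and a function $\eta:Q\to\CC^\times$ with $\eta(s_1h)=\chi(s_1)\eta(h)$ for all $h$. Let $Q$ act on $\CC[Q]$ by left multiplication, and let $t$ multiply each basis vector $h$ by $\eta(h)$. Put $p=ts_1$ and $q=s_1t$. Then $u:=p-q=(\chi(s_1)-1)q$ is invertible. Take $M=\operatorname{End}_{\CC}(\CC[Q])$ and $m=1$. Let $g_a$ be left multiplication by $s_a$, and let $g'_a$ be right multiplication by $s_a^{-1}$. Since $g_ag'_bm=s_as_b^{-1}$, all the equations hold.
\end{proof}

\section{Applications: Undecidability and complexity}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:word}, Proposition \ref{prop:five} and the construction of \S\ref{sec:realization} in turn. The forbidden pairs join the three theta graphs to each other, and join $G$ and $G'$ to them, so $\Gamma$ is connected. Also $n\geq5$.

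If $w\neq1$, then Theorem \ref{thm:realization}(2) gives $H_n(P_n\Gamma;M)\neq0$ for a complex representation $M$. This proves (1), and the category of both spaces is then $n$ by \cite{EG}.

If $w=1$, then $H_5(K;M)=0$ for every local system. By Theorem \ref{thm:realization}(1), $H_n(B_n\Gamma;M)=0$ for every module $M$, so $\cd B_n\Gamma\leq n-1$. A group of cohomological dimension $d$ has a classifying space of dimension at most $\max(d,3)$ \cite{EG}. This proves (2), and the category of both spaces is then at most $n-1$.

The last assertion follows by taking for $Q$ a finitely presented group with unsolvable word problem, which exists by the Novikov--Boone theorem \cite[Chapter 12]{Rot}.
\end{proof}

For topological complexity we use a theorem of Grant--Lupton--Oprea \cite{GLO}, which is also the lower bound used in \cite{Knu22}. If $\Pi_1,\Pi_2$ are subgroups of $\Pi$ and every conjugate of $\Pi_1$ meets $\Pi_2$ trivially, then $\TC(K(\Pi,1))\geq\cd(\Pi_1\times \Pi_2)$.

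\begin{proof}[Proof of Theorem \ref{thm:TC}]
Topological complexity is at most twice the homotopy dimension \cite{Far}. So it remains to prove $\TC\geq2n$ when $w\neq1$.

Give all the relays of $G$ and $G'$ the same width, large enough that these two blocks have the largest numbers $n_j$. Then every $n_j$ is at most $n/2$. Let $\varphi$ assign consecutive intervals of labels to the blocks, as in Remark \ref{rem:labels}, and let $\psi$ be its cyclic shift by $\max n_j$. Then $\varphi(i)\neq\psi(i)$ for every $i$.

Subdivide $\Gamma$ finely and orient its edges. Let $W$ be the right-angled Artin group generated by the pairs $(i,f)$ of a label and an edge, where two generators commute if their labels differ and their edges are disjoint. Recording the moves of the particles gives a homomorphism $P_n\Gamma\to W$. It is injective, because forgetting the labels gives the restriction to $P_n\Gamma$ of the Crisp--Wiest embedding of $B_n\Gamma$ \cite{CW}.

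Let $W_\varphi$ be generated by the $(i,f)$ with $f$ in block $\varphi(i)$, and define $W_\psi$ likewise. The retraction $W\to W_\varphi$ that kills the other generators is injective on every conjugate of $W_\varphi$ and trivial on every conjugate of $W_\psi$. So such conjugates intersect trivially.

Choose a connected component of the union of the closed cubes in the support of $Z_\varphi$, and let $\Pi_\varphi\leq P_n\Gamma$ be the image of its fundamental group. This subgroup maps into a conjugate of $W_\varphi$. The part of $Z_\varphi$ on that component is a nonzero cycle, and it lifts to the cover of $D_n(\Gamma)$ corresponding to $\Pi_\varphi$. Hence $H_n(\Pi_\varphi;M)\neq0$. The same holds for $\psi$. As $M$ is a complex representation, the K\"unneth formula gives $\cd(\Pi_\varphi\times \Pi_\psi)\geq2n$, and the theorem of Grant--Lupton--Oprea applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lists}]
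The property in question says that the fundamental group of some component of $UConf_n(\Gamma)$ has dimension $n$. It depends only on the homeomorphism type of $\Gamma$, so we may work with simple graphs. It passes from a subgraph to $\Gamma$, because the inclusion induces injections on fundamental groups. This last fact follows from the embedding of \cite{CW}, which is compatible with subgraphs.

The union of $n$ disjoint circles has the property, since one component of its configuration space is an $n$-torus. By a theorem of Mader \cite{Mad}, the finite graphs without $n$ disjoint cycles are well-quasi-ordered by topological containment. So those among them with the property have finitely many minimal members. These members and the union of $n$ circles form $\mathcal O_n$.

One can decide whether a finite graph has a subgraph homeomorphic to a given graph. An algorithm producing $\mathcal O_n$ would thus decide whether $\cd B_n\Gamma=n$, contrary to Theorem \ref{thm:main}.
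\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pspace}]
Subdivide $\Gamma$ to make it simple. By Lemma \ref{lem:key}, the group in question is zero if $n$ exceeds the number of edges. Otherwise it is the kernel of a matrix of exponential size whose entries are computable in polynomial time. Rank over a fixed prime field is in uniform NC \cite{Mul}, and so can be computed in space polylogarithmic in the size of the matrix. Thus the problem is in PSPACE.

For hardness, fix a deterministic polynomial-space Turing machine and an input. Encode by a bit string a machine configuration together with a binary counter whose range exceeds the number of configurations. Define a partial map $\Phi$ on such strings. It resets an accepting configuration to the initial one, with counter zero. Otherwise it performs one step and increments the counter, and it is undefined on invalid or rejecting configurations and on overflow. Every infinite orbit passes through a reset. Hence $\Phi$ has an infinite orbit if and only if the input is accepted.

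A Boolean circuit for $\Phi$ can be built in polynomial time. Consider the program that evaluates it gate by gate into scratch bits, halts if $\Phi$ is undefined, copies the output over the input, and starts again. This program has polynomially many control states and bits. We can arrange that each control state $q$ looks at one specified bit and, depending on its value $a$, does exactly one of three things: pass to another state $q'$, flip the bit, or halt. (To write a value, flip the bit if it is wrong and move on if it is right.) From any configuration the program halts or reaches the start of its loop. So it has a nonhalting configuration if and only if the input is accepted.

Take one register for the free abelian group on the control states, and one for $\Z^{\{0,1\}}$ for each bit. By Lemma \ref{lem:register} and the K\"unneth formula, the top cycles over $\F$ of the product of their complexes are the $\F$-valued functions $h$ on configurations of the program. Write $[q]$ and $[a]$ for the coordinate forms. For each pair $(q,a)$, forbid the pair $\{v_\lambda,v_{\lambda'}\}$ between the control register and the register of the bit read by $q$, where $(\lambda,\lambda')$ is
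\[
([q]-[q'],\,[a]),\qquad([q],\,[0]-[1]),\qquad\text{or}\qquad([q],\,[a])
\]
in the three respective cases.

By Lemma \ref{lem:register}(2), the top cycles of the resulting system are the functions $h$ that are unchanged by each step of the program and vanish on halting configurations. A nonzero such function exists exactly when some configuration never halts: one may take the indicator function of all such configurations. The system, and the pair $(\Gamma,n)$ with the least admissible widths, can be constructed in polynomial time. Corollary \ref{cor:constant} completes the reduction.
\end{proof}

\end{document}
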